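\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lead}{\operatorname{lead}}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Kodaira-Spencer ranks and small points]{Kodaira-Spencer ranks and small points on abelian schemes}
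\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{abelian scheme, Kodaira-Spencer map, Betti map, N\'eron-Tate height, relative Bogomolov conjecture}
\subjclass{11G, 14G, 14K}

\begin{abstract}
Let $A/S$ be an abelian scheme of relative dimension $g$ over $\bar\Q$, and $r'$ the rank of its Kodaira-Spencer map. When $A$ is not isotrivial and its geometric generic fibre has endomorphism ring $\Z$, we prove the relative Bogomolov conjecture for all subvarieties of dimension $<g-r'$. Over a curve no condition on endomorphisms is needed, and we obtain Zhang's conjecture on small specializations of a section whenever $r'\leq g-2$. For instance, {\it on the jacobian of $y^2=(x-t)f(x)$, of any genus $g\geq 3$, the N\'eron-Tate height of a non-torsion multisection is bounded away from $0$ outside finitely many fibres}.
\end{abstract}
\maketitle

\begin{sloppypar}

This paper is about points of small N\'eron-Tate height in a family $A/S$ of abelian varieties of dimension $g$, and about the control which the Kodaira-Spencer map $\theta$ exerts on them.

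The {\it relative Bogomolov conjecture} \cite{DGH2} predicts that such points are not Zariski-dense in a subvariety $X\subset A$ of dimension $<g$ whose multiples are dense in $A$. Its basic case, that of a non-torsion section of a simple abelian scheme over a curve with $g\geq2$, goes back to S. Zhang \cite{Z2}. The conjecture is a theorem for a single abelian variety \cite{U}\cite{Z1} and for fibre products of elliptic schemes \cite{DM}\cite{K2}. Gao and Habegger \cite{GH} have proved its analogue for torsion points. These proofs for small points compare two equidistribution measures, and a section of a simple abelian scheme of Picard number one supplies only one. We know of no published result covering such sections.

\medskip Following Y. Andr\'e \cite{A2}, we put $r'=\rk\theta$. More generally, for a subbundle $\sF\subset T_S$, let $r(\sF)$ be the rank of the restriction of $\theta$ to $\sF$. Our main result (\ref{main}) says that {\it if a section which is balanced in the sense of \ref{bal} has dense small points, then}
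$$ r(\sF)\;\geq\;\Big(\frac{g}{\dim S}-1\Big)\rk\sF\quad\text{\it for every }\sF .$$

We deduce that {\it Zhang's conjecture holds for every section of a simple non-isotrivial abelian pencil with $r'\leq g-2$} (\ref{curves}).

We also deduce that {\it the relative Bogomolov conjecture holds whenever $\dim X+r'<g$}, over a base of any dimension, if $A$ is not isotrivial and its geometric generic fibre has endomorphism ring $\Z$ (\ref{higher}).

\medskip These hypotheses are met by families of branched covers with few moving branch points, among them classical pencils with $r'=1$ and Zariski-dense monodromy in $Sp_{2g}$ (\ref{hyp}). The same pencils contradict the assertion of \cite{A2} that such monodromy forces $r'=g$ (\ref{last}). We do not prove the whole conjecture: in particular, our method says nothing about pencils with $r'\geq g-1$.

\medskip The idea is that large multiples $nP$ of a section are almost vertical, with direction given by the derivative of the Betti map. This direction is transcendental, but it lies in an algebraic subbundle of $\Lie A$, which is proper when $\theta$ is degenerate enough. Jets along $nP$ in the directions of that subbundle are then too small at the archimedean places to be compatible with the product formula.

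Several tools are borrowed. The final count is an instance of Bost's slope method \cite{Bo}, with heights of linear conditions estimated at small points as by Amoroso and David \cite{AD}. The use of a destabilizing weighted filtration is inspired by Faltings and W\"ustholz \cite{FW}, and embeddings ``stretched'' by an isogeny are a standard device of transcendence theory. In place of a zero estimate, we use the non-divergence theorem of Kleinbock and Margulis \cite{KM}, checking its hypothesis by submodularity as in \cite{ABRS}. Section 1 collects reminders, section 2 deals with the period lattice, section 3 contains the proof, and section 4 the applications.

\section{Preliminaries}

\subsection{Notation}
Let $K$ be a number field, $S$ a smooth geometrically irreducible affine $K$-variety of dimension $d\geq1$, and $\pi:A\to S$ an abelian scheme of relative dimension $g$. Let $L$ be a symmetric, rigidified, relatively very ample line bundle, $x=(x_0:\dots:x_a):A\to\PP^a$ a corresponding system of coordinates, and $\hat h$ the fibrewise N\'eron-Tate height.

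A subvariety $X\subset A$ has {\it dense small points} if $\{y\in X(\bar K):\hat h(y)\leq\eta\}$ is Zariski-dense in $X$ for every $\eta>0$. A section is identified with its image. This property does not depend on $L$. It is unaffected by isogenies, finite base change, shrinking $S$ and enlarging $K$, which we use freely.

Absolute values on a number field $F$ extend the usual ones of $\Q$, and a place $w$ has weight $n_w=[F_w:\Q_w]/[F:\Q]$. A hermitian line bundle has {\it weight} $\varphi$ in a holomorphic frame if this frame has squared norm $e^{-\varphi}$. Its curvature is then $\frac{i}{2\pi}\partial\bar\partial\varphi$.

\subsection{The Betti map}
We refer to \cite{ACZ}\cite{DGH1}. Fix a section $P$ and an embedding $\sigma:K\to\C$. On the universal covering of $S_\sigma(\C)$, periods give $\R$-linear isomorphisms $\Pi(t):V\to\Lie A_t$, holomorphic in $t$, where $V=V_\Z\otimes\R$ is the first homology of a fibre. Write $P(t)=\exp(\Pi(t)b(t))$ with $b$ real-analytic, and set
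$$\beta_t=\Pi(t)\circ db_t:\;T_tS\to\Lie A_t,\qquad v_t=\operatorname{Im}\beta_t .$$
In local coordinates, $\beta_t$ is the derivative at $s=0$ of the holomorphic function $\Pi(t+s)(b(t+s)-b(t))$. Hence it is $\C$-linear. One calls $P$ {\it non-degenerate} if $\beta_t$ is generically injective.

The pull-back to $\Lie A_t$ of $L$ with its canonical metric has weight $|z|_t^2$ in a suitable frame, for a positive definite hermitian form $|\cdot|_t^2$. The curvature $\omega$ of this metric on $A_\sigma(\C)$ is the Betti form. It is semipositive, $\omega^{g+1}=0$, and the local weights of $P^*L$ have Levi form $|\beta_t(\cdot)|_t^2$. We put $\mu=(P^*\omega)^d$.

\subsection{The Kodaira-Spencer map}
The Lie algebra of the universal vectorial extension $A^\natural$ carries the Gauss-Manin connection $\nabla$, and sits in an exact sequence
$$0\to\varOmega_{A^t}\to\Lie A^\natural\to\Lie A\to0 .$$
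Thus $\nabla$ induces a linear map $\theta:T_S\otimes\varOmega_{A^t}\to\Lie A$. We write $r(\sF)$ for the generic rank of $\theta$ on $\sF\otimes\varOmega_{A^t}$. The rank $r'=r(T_S)$ is invariant under isogeny and dominant base change \cite[\S1.4]{A2}.

\begin{lemma}\label{env}
Let $\sF\subset T_S$ be a subbundle. After shrinking $S$, there is a subbundle $\fw\subset\Lie A$ defined over $K$, of rank $\leq\rk\sF+r(\sF)$, such that $\beta(\sF)\subset\fw$ for every $\sigma$.
\end{lemma}

\begin{proof}
Since $S$ is affine, $P$ lifts to a section $\tilde P$ of $A^\natural$. For a vector field $\partial$ over $K$, the logarithmic derivative $\nabla_\partial\log\tilde P$ is an algebraic section of $\Lie A^\natural$ defined over $K$ \cite{BP}. Let $m_\partial$ be its image in $\Lie A$.

Locally $\log\tilde P=\Pi^\natural b+u$, where $\Pi^\natural$ is the horizontal period map of $A^\natural$ and $u$ is a real-analytic section of $\varOmega_{A^t}$. Differentiating and projecting to $\Lie A$ gives
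$$m_\partial=\beta(\partial)+\theta_\partial(u).$$
Take for $\fw$ the span of the $m_\partial$ and the $\operatorname{Im}\theta_\partial$, as $\partial$ runs over a basis of $\sF$.
\end{proof}

\subsection{Height inequality and equidistribution}\label{facts}
We use three known results.

\smallskip $a)$ Let $G_j$ be the nef divisor class $(x\circ jP)^*\sO(1)$, on a suitable projective model of $S$. The classes $j^{-2}G_j$ converge to a nef adelic class $H$, and intersection numbers with nef divisors pass to the limit. Moreover $M:=H^d$ equals $\int_{S_\sigma(\C)}\mu$ for every $\sigma$ \cite[\S\S4.1, 5.4, 6.1]{YZ}. In particular, non-degeneracy means $M>0$ and does not depend on $\sigma$.

\smallskip $b)$ If $P$ is non-degenerate and $h$ is a Weil height on $S$, then $h(t)\leq C(1+\hat h(P(t)))$ on a dense open subset \cite[Th. 1.6, B.1]{DGH1}.

\smallskip $c)$ If $P$ is non-degenerate and $(t_i)$ is a generic sequence with $\hat h(P(t_i))\to0$, the Galois orbits of the $t_i$ equidistribute to $\mu/M$ on each $S_\sigma(\C)$ \cite[Th. 1]{K1}\cite[Th. 6.2.3]{YZ}.

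\subsection{Local expansions}\label{coord}
Shrinking $S$, we fix a frame $e_1,\dots,e_g$ of $\Lie A$ and assume that $x_0$ does not vanish on the zero section. Let $u=(u_1,\dots,u_g)$ be $\sO(S)$-linear combinations of the $x_i/x_0$ which vanish on that section, with differentials dual to the frame. They are coordinates on the formal group.

Given a finite set $\ff\subset\sO(S)$ containing $2$ and generators of this algebra, and an absolute value, put $c(t)=\max(1,\max_{f\in\ff}|f(t)|)$. Then $h(t)=\sum_wn_w\log c_w(t)$ is a Weil height on $S$.

\begin{lemma}\label{eis}
One can choose $\ff$ and a constant $C$ with the following properties.
\begin{enumerate}
\item Let $F\supset K$ be a field with a non-archimedean absolute value, $t\in S(F)$, $y\in A_t(F)$ and $\ell\geq1$. Then $x(y+[\ell]u)$ is represented by a vector of power series $\sum X_Iu^I$ with $X_0\neq0$ and $|X_I|\leq c(t)^{C|I|}|X_0|$.
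\item For $t\in S_\sigma(\C)$, the Fubini-Study and canonical metrics of $L$ on $A_t$ agree up to a factor $c(t)^{\pm C}$, and $|e_i|_t\leq c(t)^C$.
\item $|h(x(y))-\hat h(y)|\leq C(1+h(\pi y))$ on $A(\bar K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the series $x_i(u)/x_0(u)$ and the formal group law. By the implicit function theorem in Eisenstein's form, their coefficients of degree $i\geq1$ are polynomials of degree $O(i)$, with integer coefficients, in finitely many elements of $\sO(S)$. Put these elements in $\ff$. After dilating $u$ by an element of absolute value $c(t)^{O(1)}$, the group law has integral coefficients, hence so has $[\ell]$. This proves (1) for $y=0$, uniformly in $\ell$.

Now take a finite complete system of bihomogeneous addition laws, of a common bidegree $(e,e)$, with coefficients in $\sO(S)$. By the Nullstellensatz, after enlarging $\ff$, one of them takes at $(x(y),x(0))$ a value of norm $\geq c(t)^{-O(1)}|x(y)|^e$, where $x(0)$ is normalized by $x_0=1$. Evaluating this law at $(x(y),x([\ell]u))$ gives the required series.

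(2), (3) The comparison of metrics, and (3), are the Silverman-Tate estimates: apply the Nullstellensatz to the duplication formulas and sum Tate's series. On the chart $x_l\neq0$, the functions $e_i(x_j/x_l)$ are polynomials over $\sO(S)$ in the affine coordinates. So $e_i$ has Fubini-Study length $\leq c(t)^{O(1)}$ everywhere on $A_t$. The form $|\cdot|^2_t$ is the average of the Fubini-Study form under translations, whence the last bound.
\end{proof}

\section{The Betti directions and the period lattice}

\subsection{Balanced sections}
Fix $\sigma$. For a real subspace $W\subset V$, let $i(W)$ be the generic real dimension of $(db_t)^{-1}(W)$. By analyticity, this value is taken on a dense open subset of the universal covering.

\begin{defn}\label{bal}
The section $P$ is {\it balanced} if, for some $\sigma$, one has $i(W)\leq\frac dg\dim W$ for all real subspaces $W\subset V$.
\end{defn}

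Taking $W=0$, one sees that a balanced section is non-degenerate.

\begin{lemma}\label{crit}
$P$ is balanced in each of the following cases:
\begin{enumerate}
\item $P$ is non-degenerate and the monodromy is irreducible on $V$;
\item $d=1$, the geometric generic fibre has no isotrivial factor, and $\Z P$ is Zariski-dense in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f(W)=i(W)-\frac dg\dim W$ is invariant under monodromy and satisfies $f(W+W')+f(W\cap W')\geq f(W)+f(W')$. The subspaces on which it is maximal are therefore stable under intersection, and the smallest of them, $W_0$, is invariant. In case (1), $W_0$ is $0$ or $V$, where $f$ vanishes.

In case (2), the Zariski closure of the affine monodromy group of $b$ contains all translations of $V$ \cite[Th. 3]{A1}. So the image of $b$ lies in no proper affine subspace, that is, $i(W)\leq1$ for $W\neq V$. Suppose $f(W_0)>0$. Then $i(W_0)=1$ and $\dim W_0<g$.

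Let $J_t$ be the complex structure on $V$ at $t$. By semisimplicity, $W_0$ is the image of an invariant projector, whose Hodge components are horizontal by the theorem of the fixed part \cite[4.1.2, 4.2.6]{D}. Hence $J_tW_0$ does not depend on $t$. For generic $t$, the $J_t$-complex line $\operatorname{Im}db_t$ meets $W_0$, so it lies in the fixed proper subspace $W_0+J_tW_0$. This subspace has $i=2$, a contradiction.
\end{proof}

\subsection{Compressing the metric}
Where $\beta_t$ is injective, write $z=z^v+z^\perp$ for the orthogonal decomposition of $z\in\Lie A_t$ along $v_t$. For $0<\tau<1$, put
\begin{equation}\label{Q}
Q_t(z)=\tau|z^v|_t^2+|z^\perp|_t^2 .
\end{equation}

\begin{lemma}\label{km}
Assume $P$ balanced at $\sigma$. Let $\sK\subset S_\sigma(\C)$ be a compact set on which $\beta$ is injective, and $\delta>0$. The set of $t\in\sK$ for which some non-zero period $\gamma$ satisfies $Q_t(\gamma)\leq2\tau^{d/g+\delta}$ has measure tending to $0$ with $\tau$.
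\end{lemma}

\begin{proof}
It suffices to work on a small ball $B$. The Gram-Schmidt process gives isometries $O(t):(V,|\Pi(t)\cdot|_t)\to\R^{2g}$, real-analytic in $t$, which send $\operatorname{Im}db_t$ to the span of the first $2d$ basis vectors. Put
$$a_\tau(t)=\tau^{-d/2g}\operatorname{diag}(\tau^{1/2}I_{2d},I_{2g-2d})\,O(t).$$
We must bound the measure of the set where $a_\tau(t)V_\Z$ has a non-zero vector of length $\leq\epsilon'=\sqrt2\,\tau^{\delta/2}$.

By \cite[Th. 5.2]{KM}, this measure is $O(\epsilon'^\alpha)$ provided that, uniformly in $\tau$ and in the non-zero decomposable $w\in\bigwedge^jV_\Z$, the function $\|a_\tau(t)w\|$ is $(C,\alpha)$-good on a fixed enlargement of $B$ and has supremum on $B$ bounded below.

The coordinates of $a_\tau(t)w$ lie in a fixed finite-dimensional space of real-analytic functions. So the first condition holds for $B$ small \cite[Prop. 2.1]{Kl}.

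For the second, let $w$ be any real decomposable unit $j$-vector, spanning $W$. For generic $t$, some coordinate of $O(t)w$ having exactly $i(W)$ indices $\leq2d$ is non-zero. In $a_\tau(t)w$, a coordinate with $i$ such indices is multiplied by $\tau^{(i-dj/g)/2}$, which is $\geq1$ when $i\leq dj/g$. Since $i(W)\leq dj/g$, compactness of the set of such $w$ gives a uniform lower bound. It extends to integral $w$, whose norms are bounded below.
\end{proof}

\section{Jets along a large multiple of the section}

\subsection{Statement and parameters}

\begin{thm}\label{main}
Let $P$ be a balanced section with dense small points. Let $\sF\subset T_S$ and $\fw\subset\Lie A$ be subbundles defined over $K$, of ranks $p$ and $k$, such that $\beta(\sF)\subset\fw$ for every $\sigma$. Then $pg\leq kd$. Consequently, $r(\sF)\geq(\frac gd-1)\rk\sF$ for every subbundle $\sF\subset T_S$.
\end{thm}

The second assertion follows from the first and \ref{env}. To prove the first, assume $pg>kd$. Then $1\leq p\leq k<g$ and $d<g$. Choose the frame of \ref{coord} so that $e_1,\dots,e_k$ span $\fw$, and use it to identify the fibres of $\Lie A$ with $\C^g$. Put $\delta=1/(6g^2)$.

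We choose the following data in order, each sufficiently small or large in terms of the preceding ones:
\begin{itemize}
\item a small number $\zeta>0$;
\item compact sets $\sK_\sigma\subset S_\sigma(\C)$ on which $\beta$ is injective, whose interiors have $\mu$-measure $>(1-\zeta)M$;
\item a large integer $R$, with $\tau=(1+R^2)^{-1}$, $\kappa=\log(1/\tau)$ and $\varepsilon=\tau^{d/g+\delta}>\tau$;
\item a large integer $q$, with $n=Rq$, so that $\tau=q^2/(n^2+q^2)$;
\item a large integer $\ell$, in particular with $\varepsilon\ell^2\geq1$;
\item a large integer $\nu$, with $N=\nu\ell^2$ and $T=\varepsilon N\geq\nu$.
\end{itemize}
Constants written $C$ depend on none of these. Constants written $C_\sK$ may depend on the $\sK_\sigma$.

Consider the immersion of $A$ into a projective space given by
$$\Psi(y)=x(y)\otimes x(\ell y)\otimes x(q\ell P(\pi y))\otimes(1,\ff(\pi y)).$$
One has $\Psi^*\sO(1)\cong L^{1+\ell^2}\otimes\pi^*(P^*L)^{q^2\ell^2}$. By \ref{eis}, the Fubini-Study metric differs from the canonical one by a factor $c(\pi y)^{\pm C}$.

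Let $E$ be the space of restrictions to $A$ of forms of degree $\nu$. Fix a basis of $E$ consisting of monomials. At each place, give $E$ the maximum norm or the hermitian norm of the coefficients in this basis, according as the place is finite or not. We use the same norms on other coordinate spaces.

\smallskip Give $u_1,\dots,u_k$ the weight $2$ and $u_{k+1},\dots,u_g$ the weight $3$. Let $E^j\subset E$ consist of those $F$ whose expansion at $nP+u$ has no monomial of weight $<j$. Let $F\in E^j$ and $t\in S$, and choose a vector $\Psi_t$ representing $\Psi(nP(t))$. Represent $\Psi(nP(t)+u)$ by a vector of power series with constant term $\Psi_t$, and substitute it in $F$. The part of weight $j$ of the result depends only on $\Psi_t$. We denote it by $\lead_j(F,t)$.

Quadratic monomials have weight $\geq4$. Hence {\it the filtration and the leading forms are unchanged if $u$ is replaced by the exponential coordinates $z$}. This is why no factorials will appear.

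Let $r_j$ be the number of monomials of weight $j$, and put
\begin{equation}\label{JD}
J=\sum_{j<T}r_j\sim\frac{T^g}{g!\,2^k3^{g-k}},\qquad
\Delta=\Big\lceil(1+\zeta)M\,\frac{(n^2+q^2)^dN^d}{d!}\Big\rceil .
\end{equation}

\subsection{Normal slices}
Cover the $\sK_\sigma$ by finitely many coordinate charts. For $t\in\sK_\sigma$ and $Q_t(z_0)\leq1$, define a holomorphic map $\iota$ on the ellipsoid $\{Q_t\leq1\}$ by
$$\iota(z)=nP(t+s)+\exp_{t+s}(z),\qquad s=-\frac{n}{n^2+q^2}\,\beta_t^{-1}\big((z-z_0)^v\big).$$
Note that $\iota(z_0)=nP(t)+\exp_t(z_0)$. The ellipsoid is very long in the direction $v_t$; the shift $s$ compensates for this.

\begin{lemma}\label{slice}
Let $\eta>0$. For $q$ and then $\ell$ large enough, and for all $t$ and $z_0$ as above, the Fubini-Study metric of $\iota^*\Psi^*\sO(\nu)$ has, in a suitable frame, a weight $\varphi$ with $|\varphi-NQ_t|\leq\eta N$.
\end{lemma}

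\begin{proof}
Here the implied constants may depend on $R$ and $\sK_\sigma$. One has $s=O(1/q)$. Choose $\gamma\in V_\Z$ with $nb(t)-\gamma$ bounded. Then $Z(s)=\Pi(t+s)(nb(t+s)-\gamma)$ is a holomorphic logarithm of $nP(t+s)$, and
$$Z(s)=Z(0)+n\beta_ts+O(|s|+n|s|^2).$$
Since $n\beta_ts=-(1-\tau)(z-z_0)^v$, the point $\iota(z)$ has the logarithm
$$Z_1+z^\perp+\tau z^v+O(1/q),$$
with $Z_1$ bounded and independent of $z$. Up to a pluriharmonic function and $O(1/q)$, the canonical weight of $\iota^*L$ is therefore $|z^\perp|_t^2+\tau^2|z^v|_t^2$.

By Taylor's formula, the weight of $\iota^*\pi^*(P^*L)^{q^2}$ is $q^2|\beta_ts|_t^2+O(q^2|s|^3)$ up to a pluriharmonic function. With the same conventions, this is $\tau(1-\tau)|z^v|_t^2$. The sum of the two weights is $Q_t(z)$, and pluriharmonic functions are removed by a change of frame.

The remaining factor $L^\nu$ and the passage to the Fubini-Study metric contribute $O(\nu)=O(N/\ell^2)$.
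\end{proof}

Write $z=z'+z''$ for the $Q_t$-orthogonal decomposition with $z'\in\fw_t$. For $F\in E^j$, the restriction of $F\circ\iota$ to the curve
\begin{equation}\label{disc}
\xi\mapsto\xi^2z'+\xi^3z''
\end{equation}
vanishes to order $\geq j$ at $\xi=0$, because $F$ has weighted order $\geq j$ over {\it every} point of the base. If $z_0=0$, the coefficient of $\xi^j$ is, up to the normalization of the frame, the value of $\lead_j(F,t)$ at $(z',\,z''\bmod\fw_t)$.

\subsection{The number of independent jets}
Fix a vector with entries in $K(S)$ representing $\Psi\circ nP$. The coefficients of the leading forms then become rational functions on $S$.

\begin{lemma}\label{upper}
The coefficients of all $\lead_j(F,\cdot)$, for $j<T$ and $F\in E^j$, lie in a space $\sW\subset K(S)$ of dimension $\leq\Delta$.
\end{lemma}

\begin{proof}
Take a smooth projective model of $S$ on which $\Psi\circ nP$ and $(1,\ff)$ define morphisms, and let $D$ and $B$ be the corresponding nef divisors. Apply \ref{eis}(1) to the divisorial valuations of $K(S)$. It shows that the coefficients are sections of $\nu(D+\lceil C\varepsilon\ell^2\rceil B)$.

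Now $D\sim G_n+G_{\ell n}+G_{q\ell}+B$. By \ref{facts} $a)$, as $\ell\to\infty$,
$$\ell^{-2d}\,(D+\lceil C\varepsilon\ell^2\rceil B)^d\to((n^2+q^2)H+C\varepsilon B)^d .$$
For $q$ large, the limit is $<(1+\zeta/2)(n^2+q^2)^dM$. Asymptotic Riemann-Roch concludes the proof.
\end{proof}

Thus $\dim E/E^T\leq J\Delta$. The next lemma says that this bound is nearly attained.

\begin{lemma}\label{lower}
$\dim E/E^T\geq(1-C\zeta)J\Delta$.
\end{lemma}

\begin{proof}
We work at an embedding $\sigma$ where $P$ is balanced. Let $\sG$ be the open set of interior points $t$ of $\sK_\sigma$ at which all non-zero periods satisfy $Q_t>2\varepsilon$. By \ref{km}, $\mu(\sG)\geq(1-\zeta)M$ for $R$ large. Consider the open tube
$$\sT=\{nP(t)+\exp_tz\;:\;t\in\sG,\;\;2Q_t(z')+3Q_t(z'')<(1-\zeta)\varepsilon\}.$$

{\it Volume of the tube.} Put $m=g+d$ and $\Omega=\omega+q^2\pi^*P^*\omega$, so that $\Omega^m/m!=(\omega^g/g!)\wedge q^{2d}\pi^*\mu/d!$. For $t\in\sG$, the exponential is injective on the ellipsoid defining $\sT$. The determinant of $Q_t$ relative to $|\cdot|_t^2$ is $\tau^d$, and $q^2/\tau=n^2+q^2$. Hence
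\begin{equation}\label{vol}
\int_\sT\frac{\Omega^m}{m!}=\frac{(n^2+q^2)^d\mu(\sG)}{d!}\cdot\frac{(1-\zeta)^g\varepsilon^g}{g!\,2^k3^{g-k}} .
\end{equation}

{\it Decay in the tube.} Let $F\in E^T\otimes\C$ have Fubini-Study norm $\|F\|\leq1$ everywhere, and let $y=nP(t)+\exp_tz_0$ be a point of $\sT$, with $z_0$ in the ellipsoid. Put $\varrho=(1+\zeta)^{1/6}$ and $\psi(\varrho)=\varrho^4Q_t(z_0')+\varrho^6Q_t(z_0'')$. Apply Schwarz's lemma on $|\xi|\leq\varrho$ to the curve \eqref{disc} through $z_0$, in the slice attached to $(t,z_0)$. By \ref{slice},
$$N^{-1}\log\|F\|^2(y)\leq\psi(\varrho)-\psi(1)-2\varepsilon\log\varrho+2\eta .$$
Moreover $\psi(\varrho)-\psi(1)\leq2\varrho^6(1-\zeta)\varepsilon\log\varrho=2(1-\zeta^2)\varepsilon\log\varrho$. We fix $\eta=\frac12\zeta^2\varepsilon\log\varrho$ in \ref{slice}. Then $\|F\|^2\leq e^{-2\eta N}$ on $\sT$.

{\it Counting.} Let $\tilde A$ be a smooth projective compactification of $A_\sigma$ to which $\Psi$ extends, with a volume form $dV$. Let $\omega_\Psi\geq0$ be the pull-back of the Fubini-Study form. The Bergman functions $\mathcal B_\nu$ of $H^0(\tilde A,\Psi^*\sO(\nu))$ satisfy the local Morse inequalities \cite{Be}: $\nu^{-m}\mathcal B_\nu$ is uniformly bounded, and pointwise
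$$\limsup\nu^{-m}\mathcal B_\nu\,dV\leq\omega_\Psi^m/m! .$$
The Bergman function of $E^T$ is at most $\mathcal B_\nu$, and it is exponentially small on $\sT$ by the previous step. Integrating it gives
$$\dim E^T\leq\nu^m\int_{\tilde A\setminus\sT}\frac{\omega_\Psi^m}{m!}+o(\nu^m).$$
As $\Psi$ is birational onto its image, $\dim E=\nu^m\int_{\tilde A}\omega_\Psi^m/m!+o(\nu^m)$. Therefore $\dim E/E^T\geq\nu^m\int_\sT\omega_\Psi^m/m!-o(\nu^m)$.

Finally, as $\ell\to\infty$, local potentials of $\ell^{-2}\omega_\Psi$ converge locally uniformly on $A_\sigma(\C)$ to those of $\Omega$. The Monge-Amp\`ere measures then converge weakly \cite{BT}. Since $\sT$ is open and independent of $\ell$,
$$\liminf_\ell\int_\sT(\ell^{-2}\omega_\Psi)^m\geq\int_\sT\Omega^m .$$
It remains to compare \eqref{vol} with \eqref{JD}.
\end{proof}

\subsection{The size of the leading forms}
Let $t\in S(\bar K)$. For each $j<T$, let $\phi_j$ be the restriction of $\lead_j(\cdot,t)$ to some subspace of $E^j\otimes\bar K$, and let $\rho_j$ be its rank. For a place $w$ of a field of definition, put
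$$\Phi_w=\sum_{j<T}\Big(\log\big\|\textstyle\bigwedge^{\rho_j}\phi_j\big\|_w-\rho_j\nu\log|\Psi_t|_w\Big),\qquad
\mathrm{def}=\displaystyle\sum_{j<T}(r_j-\rho_j),$$
where $\|\cdot\|_w$ is the operator norm.

\begin{lemma}\label{size}
\begin{enumerate}
\item If $w$ is finite, $\Phi_w\leq CJT\log c_w(t)$.
\item If $w$ is archimedean, $\Phi_w\leq CJT(\log c_w(t)+\kappa)$.
\item If $w$ is archimedean and sends $t$ into some $\sK_\sigma$, then
$$\Phi_w\leq JT\Big(-\frac{\kappa}{24g(g+1)}+C_\sK\Big)+C\,T\kappa\cdot\mathrm{def}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from \ref{eis}(1), applied to the first two factors of $\Psi$.

At an archimedean place, an $F$ of norm $1$ has Fubini-Study norm $\leq1$ everywhere, and we may rescale so that $|\Psi_t|=1$. Factors polynomial in $N$ are absorbed in $e^{CT}$.

(2) Restrict $F$ to the fibre $A_t$, and to a polydisc $|z_i|\leq\sqrt\varepsilon\,c(t)^{-C}$ centred at $nP(t)$. By \ref{eis}(2), in a suitable frame the weight is $O(T+\nu\log c(t))$ on this polydisc. Cauchy's inequalities bound the coefficients of $\lead_j(F,t)$ by $(c(t)/\varepsilon)^{CT}$. This gives (2), as $\log(1/\varepsilon)\leq\kappa$.

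(3) Let $G'$ and $G''$ be the matrices passing from $(z_1,\dots,z_k)$ and $(z_{k+1},\dots,z_g)$ to orthonormal coordinates for the forms induced by $Q_t/\varepsilon$ on $\fw_t$ and on $\Lie A_t/\fw_t$. Use \ref{slice} with $z_0=0$, and Cauchy's inequality on the curves \eqref{disc}. They show that, in these orthonormal coordinates, $\lead_j(F,t)$ is bounded by $e^{CT}$ on the unit polydisc. Hence $\phi_j=U_j\circ\phi_j'$, where $\|\phi_j'\|\leq e^{CT}$ and $U_j$ is the substitution of $(G',G'')$ in forms of weight $j$.

For $R$ large, $G'^{-1}$ and $G''^{-1}$ have norm $\leq1/\tau$, so that $\|U_j^{-1}\|\leq e^{CT\kappa}$. Considering singular values, we get
$$\big\|\textstyle\bigwedge^{\rho_j}U_j\big\|\leq|\det U_j|\;e^{CT\kappa(r_j-\rho_j)} .$$
Over the monomials of weight $<T$, a variable of weight $e$ has mean exponent asymptotic to $T/(e(g+1))$. Therefore
$$\sum_{j<T}\log|\det U_j|=\frac{JT}{g+1}\Big(\frac12\log|\det G'|+\frac13\log|\det G''|+o(1)\Big).$$

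The space $\fw_t$ contains the $p$-dimensional subspace $\beta_t(\sF_t)$ of $v_t$. So \eqref{Q} gives
$$|\det G'|^2\leq C_\sK\,\tau^p\varepsilon^{-k},\qquad|\det G'\det G''|^2\leq C_\sK\,\tau^d\varepsilon^{-g}.$$
Write the bracket as $\frac16\log|\det G'|+\frac13\log|\det G'\det G''|+o(1)$. It is at most
$$-\frac\kappa{12}\Big(p-\frac{kd}g-k\delta-2g\delta\Big)+C_\sK\;\leq\;-\frac\kappa{24g}+C_\sK,$$
since $p-kd/g\geq1/g$ and $3g\delta=1/(2g)$.
\end{proof}

\subsection{End of the proof of theorem \ref{main}}
By \ref{facts} $b)$ and $c)$, the points $t\in S(\bar K)$ with the following properties are Zariski-dense:
\begin{itemize}
\item $h(t)\leq C$ and $\hat h(P(t))\leq(\ell n)^{-2}$;
\item a proportion $\geq1-\zeta$ of the complex embeddings of $K(t)$ send $t$ into the $\sK_\sigma$.
\end{itemize}
For such a point, $h(\Psi_t)\leq C$ by \ref{eis}(3). By \ref{upper}, we can choose $\Delta$ of them, $t_1,\dots,t_\Delta$, at which our representative of $\Psi\circ nP$ is defined and non-zero, and such that no non-zero element of $\sW\otimes\bar K$ vanishes at all of them.

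For $j<T$, put $E_{j,0}=E^j\otimes\bar K$. Let $\phi_{j,i}$ be the restriction of $\lead_j(\cdot,t_i)$ to $E_{j,i-1}$, with rank $\rho_{j,i}$ and kernel $E_{j,i}$. Then $E_{j,\Delta}=E^{j+1}\otimes\bar K$. By \ref{lower},
\begin{equation}\label{defect}
\sum_{i,j}(r_j-\rho_{j,i})=J\Delta-\dim E/E^T\leq C\zeta J\Delta .
\end{equation}

Let $h$ also denote the height of subspaces of $E\otimes\bar K$, defined by Pl\"ucker coordinates in the monomial basis. It is non-negative, and $h(E)=0$. Compose $\phi_{j,i}$ with a coordinate projection which maps its image isomorphically onto $\bar K^{\rho_{j,i}}$. The product formula then gives
$$h(E_{j,i})\leq h(E_{j,i-1})+\sum_wn_w\log\big\|\textstyle\bigwedge^{\rho_{j,i}}\phi_{j,i}\big\|_w .$$

Sum these inequalities over $i$ and $j$, and apply \ref{size} at each $t_i$. The terms $\rho_{j,i}\,\nu\,h(\Psi_{t_i})$ and those involving $\log c_w(t_i)$ contribute at most $CJT\Delta$. The archimedean places outside the $\sK_\sigma$ have total weight $\leq\zeta$. With \eqref{defect}, we obtain
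$$0\leq\frac{h(E^T)}{JT\Delta}\leq-\frac{(1-\zeta)\kappa}{24g(g+1)}+C\zeta\kappa+C_\sK .$$
Choose $\zeta$ so small that the coefficient of $\kappa$ is negative. This fixes $C_\sK$. For $R$ large, the right-hand side is negative, which is the desired contradiction. \qed

\section{Abelian schemes with degenerate Kodaira-Spencer map}

All varieties in this section are defined over $\bar\Q$.

\subsection{Abelian pencils}

\begin{thm}\label{curves}
Let $A$ be an abelian scheme of relative dimension $g$ over a curve $S$, whose geometric generic fibre has no isotrivial factor, and assume $r'\leq g-2$. Let $P$ be a section with $\Z P$ Zariski-dense in $A$. Then there is $\eta>0$ such that $\hat h(P(t))\geq\eta$ for all but finitely many $t\in S(\bar\Q)$.

In particular, if the geometric generic fibre is simple, this holds for every non-torsion section over every finite covering of $S$.
\end{thm}

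\begin{proof}
By \ref{crit}(2), $P$ is balanced. If it had dense small points, theorem \ref{main} with $\sF=T_S$ would give $r'\geq g-1$.
\end{proof}

\subsection{Bases of higher dimension}

\begin{thm}\label{higher}
Let $A/S$ be a non-isotrivial abelian scheme of relative dimension $g$ whose geometric generic fibre has endomorphism ring $\Z$. Let $X\subset A$ be an irreducible subvariety which dominates $S$ and is not a torsion multisection. Then $X$ does not have dense small points in any of the following cases:
\begin{enumerate}
\item $\dim X+r'<g$;
\item $\dim S<\dim X<g$;
\item $\dim X=\dim S$, the family has maximal variation, and $(1+\rk\theta_\partial)\dim S<g$ for some non-zero rational vector field $\partial$ on $S$.
\end{enumerate}
\end{thm}

\begin{proof}
After a finite base change and an isogeny, $A$ is pulled back from the universal abelian scheme over a moduli space $\sA_{g,l}$ with level structure. In cases (1) and (2), let $S'$ be a smooth affine dense open subset of the image of $X$ in the universal scheme. In case (3), let $S'$ be such a subset of $X$. Put $d=\dim S'$, so that $1\leq d\leq\dim X<g$.

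Over $S'$ we have an abelian scheme with the same $r'$, and a tautological section $P$. If $X$ has dense small points, so has $P$.

For a simple generic fibre and a non-torsion section, Gao's formula \cite[Th. 1.1]{G} says that the generic real rank of the Betti map is twice the minimum of $g$ and the dimension of the image in the universal scheme. So $P$ is non-degenerate. The monodromy is irreducible, by \cite[\S4.4]{D} (cf. \cite[\S4.2]{A2}). Hence $P$ is balanced, by \ref{crit}(1).

Now apply \ref{main}. In case (1), $\sF=T_{S'}$ gives $r'\geq g-d$. In case (2), take for $\sF$ the kernel of the differential of $S'\to\sA_{g,l}$; it is non-zero and $r(\sF)=0$, so that $d\geq g$. In case (3), the line spanned by $\partial$ gives $(1+\rk\theta_\partial)\,d\geq g$. Each conclusion contradicts the hypothesis.
\end{proof}

\subsection{Moving branch points}
Consider the jacobians of a family of coverings of a fixed curve, in which all branch points are fixed except $e$ simple ones. Then $r'\leq e$. Indeed, differentiate a relative holomorphic form while keeping the point of the fixed curve constant. Near a moving ramification point, with local coordinate $u$ such that $u^2=x-a(t)$, this amounts to applying $\partial_t-\frac{a'(t)}{2u}\partial_u$ to a local primitive. The result is holomorphic if the form vanishes at $u=0$. So the forms vanishing at the $e$ moving ramification points are killed by every $\theta_\partial$, and the bound follows from the symmetry of $\theta_\partial$.

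\begin{cor}\label{hyp}
Let $f\in\bar\Q[x]$ be squarefree of degree $2g+1-e$, with $e\geq1$. Let $A$ be the jacobian of the family of curves of genus $g$
$$y^2=f(x)(x-t_1)\cdots(x-t_e),$$
and assume $2e<g$. Then no non-torsion multisection of $A$ has dense small points. In particular, for $e=1$ and $g\geq3$, the height of a non-torsion multisection is bounded away from $0$ outside finitely many fibres.
\end{cor}

\begin{proof}
When $t_1$ alone varies, the monodromy is already Zariski-dense in $Sp_{2g}$ \cite[10.1.16]{KS}. So $A$ is not isotrivial and its geometric endomorphism ring is $\Z$. As $\dim X+r'\leq2e<g$, theorem \ref{higher}(1) applies.
\end{proof}

\begin{rems}\label{last}
$i)$ On the pencil $y^2=(x-t)f(x)$, one has
$$\frac{\partial}{\partial t}\,\frac{(x-t)\,dx}{y}=-\frac12\,\frac{dx}{y},$$
and both forms are of the first kind when $g\geq2$. This pencil therefore contradicts theorems 4.2.2 and 4.3.1 in the June 2016 arXiv version of \cite{A2}, as well as theorem 2.5.2, on which they rest. The proof of the latter uses the whole tangent map of the period torsor, whereas only its horizontal part computes the tangent directions of the base. The two facts quoted above from \cite{A2} are independent of these statements.

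\smallskip $ii)$ For a pencil with $r'\geq g-1$, the subbundle $\fw$ of \ref{env} may be all of $\Lie A$, and the gain in \ref{size}(3) disappears. To reach such pencils one would need arithmetic information about the Betti direction other than an algebraic linear relation.
\end{rems}

\end{sloppypar}
\end{document}
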